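\documentclass[12pt]{amsart}
\usepackage[totalwidth=480pt,totalheight=680pt]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{main}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Htwo}{\mathbb H^2}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}

\title[Images of harmonic maps]{Images of harmonic maps without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the image of the complete harmonic embedding of the complex plane
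into the hyperbolic plane with an arbitrary polynomial Hopf differential. The
cross-ratios of its vertices are given by an explicit, everywhere summable
series in the coefficients of the polynomial. We also disprove the conjecture
that the Gaiotto--Moore--Neitzke integral equation gives these cross-ratios for
all polynomials with simple zeros.
\end{abstract}
\maketitle

In this paper, we compute the image of a complete harmonic embedding
$u:\C\to\Htwo$ from its Hopf differential, when the latter is any polynomial.
If the degree is $n$, the image is an ideal polygon with $N=n+2$ vertices
\cite{HTTW}. Au and Wan \cite{AW}, following Shi and Tam \cite{ST}, asked for
an explicit relation between the coefficients and the vertices, and they found
one for the family $(z^{2m}-cz^{m-1})dz^2$. We answer the question with no
assumption on the symmetry, on the size of the coefficients, or on the
multiplicities of the zeros.

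The answer is as follows. Let $n\ge2$ and let $\cP$ be the space of polynomials
$z^n+\sum_{k=2}^na_kz^{n-k}$. Every Hopf differential of degree $n$ is
equivalent to $4P\,dz^2$ with $P\in\cP$. For any polynomial $V$ of degree $n$,
the ratio of two independent solutions of $y''=Vy$ has a limit in each of $N$
sectors at infinity. These limits $v_j$, $j\in\mathbb Z_N$, are defined up to a
M\"obius transformation, and we call them the \emph{vertices} of $V$. We say
that $V$ is \emph{polygonal} if they are distinct and lie on a circle in their
cyclic order. They then span an ideal polygon $\Pi(V)$ in the disc to the left
of this circle.

\begin{main}\label{A}
For every $P\in\cP$, there is exactly one continuous map $\la\mapsto Q_\la$
from the closed unit disc to $\cP$, holomorphic in the interior, such that
$Q_0=P$ and $\la^{-1}Q_\la$ is polygonal for $|\la|=1$. It depends real
analytically on $P$. For $|\la|=1$, the image of the complete harmonic
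embedding with Hopf differential $4\la^{-1}P\,dz^2$ is, up to isometry, the
interior of $\Pi(\la^{-1}Q_\la)$.

In particular, for every $P\in\cP$, the vertices of the image for $4P\,dz^2$
satisfy
$$
\log\frac{(v_1-v_{-1})(v_2-v_0)}{(v_0-v_{-1})(v_2-v_1)}
=\lim_{\delta\to0^+}\sum_{d=0}^\infty\frac{\Theta_d(a,\bar a)}{\Gamma(1+\delta d)},
$$
where the $\Theta_d$ are homogeneous polynomials of degree $d$, obtained from
integrals of a Bessel function by the algebraic recursion
\eqref{eq-rec}.
\end{main}

Replacing $a_k$ by $e^{-2\pi ijk/N}a_k$ shifts the indices by $j$, so this one
formula determines the polygon. For the family of Au and Wan, $Q_\la$ is linear
in $\la$, and their formula is recovered in Corollary~\ref{cor-AW}.

A different answer has been conjectured, based on the work of Gaiotto, Moore
and Neitzke \cite{GMN}; see also \cite{AM}. Suppose that $P$ has simple zeros.
The $\zeta\in\C^*$ for which $\zeta^{-2}P\,dz^2$ has a horizontal saddle
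connection form finitely many rays $\ell_{\gamma'}$. On each open sector
between these rays, the horizontal strips define a triangulation of the
$N$-gon. Each diagonal has a cycle $\gamma$, a period $Z_\gamma$ of
$\sqrt P\,dz$, and a cross-ratio, namely that of the quadrilateral around it.
The conjecture states, up to sign conventions, that the cross-ratios of the
image for $4\zeta^{-2}P\,dz^2$ are the values on $|\zeta|=1$ of a solution of
\begin{equation}\label{eq-GMN}
\cX_\gamma(\zeta)=\exp\Bigg(\frac{Z_\gamma}{\zeta}+\zeta\bar Z_\gamma
+\sum_{\gamma'}\frac{\langle\gamma,\gamma'\rangle}{4\pi i}
\int_{\ell_{\gamma'}}\frac{\zeta'+\zeta}{\zeta'-\zeta}
\log\big(1+\cX_{\gamma'}(\zeta')\big)\frac{d\zeta'}{\zeta'}\Bigg).
\end{equation}
The equation was first proposed for large periods. Neitzke \cite{Ne} put it
forward for all polynomials with simple zeros, and Dumas and Neitzke \cite{DN}
found numerical support for this in low degrees.

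\begin{main}\label{B}
For every sufficiently large odd $n$, there is a $P\in\cP$ with simple zeros
for which the cross-ratios of the images are not given by any solution of
\eqref{eq-GMN}.
\end{main}

The examples have small periods, so they do not contradict the prediction for
large periods. They also disprove the version of \eqref{eq-GMN} for the
equation $\hbar^2y''=Py$ proposed in \cite{Ga}, if it is asserted for all
$\hbar$.

Theorem~\ref{A} is related to the loop group method of Dorfmeister, Pedit and
Wu \cite{DPW}, which produces harmonic maps from holomorphic data by an Iwasawa
factorization. For the target $\Htwo$, this factorization generally fails on a
singular set \cite{BRS}. It has been shown to be global for some radially
symmetric data, as in \cite{DGR}. The idea of letting the coefficients of an
ordinary differential equation depend on $\la$, and of finding them recursively
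from a reality condition, was used by Heller, Heller and Traizet \cite{HHT} on
the four-punctured sphere with small weights. Our main new point is that the
polygonal condition forces the factorization to exist at every point. This
gives global uniqueness, and it allows us to leave the perturbative range. Such
uniqueness is not automatic, since the corresponding statement for real
sections of the Deligne--Hitchin twistor space is false \cite{HH}. Our argument
also applies to closed surfaces, where it characterizes the complex landslides
of Bonsante, Mondello and Schlenker \cite{BMS}.

Section~\ref{sec-back} collects the facts that we need about harmonic maps and
about the equation $y''=Vy$. Section~\ref{sec-frames} contains the
factorization. We prove Theorem~\ref{A} in Section~\ref{sec-image} and
Theorem~\ref{B} in Section~\ref{sec-GMN}. Closed surfaces are treated in
Section~\ref{sec-closed}.

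\section{Background}\label{sec-back}

Throughout, $\D$ is the open unit disc, $\omega=e^{2\pi i/N}$, and $\Sigma_j$
is the sector $|\arg x-2\pi j/N|<\pi/N$. For $\mu\in\C^*$ we put
$(T_\mu V)(\xi)=\mu^{-n}V(\mu\xi)$, so that $T_\mu$ acts on $\cP$ by
$a_k\mapsto\mu^{-k}a_k$.

\subsection{Harmonic maps with polynomial Hopf differential}
Let $P\in\cP$ and $|\la|=1$. Let $u$ be the complete harmonic embedding with
Hopf differential $4\la^{-1}P\,dz^2$ \cite{WA}, and write
$\|\partial u\|^2=4e^{2w}$. Then $|P|<e^{2w}$, and
\begin{equation}\label{eq-vortex}
w_{z\bar z}=e^{2w}-|P|^2e^{-2w},\qquad
u^*ds^2=4\big|\la^{-1}e^wdz+\bar Pe^{-w}d\bar z\big|^2.
\end{equation}
By Li \cite[Theorem 1.1]{Li}, the first equation has only one smooth solution
on $\C$. The image of $u$ is the interior of an ideal $N$-gon. If $\mu^N=\la$,
its $j$th vertex is the limit of $u$ along any ray in $\mu\Sigma_j$
\cite{HTTW,ST}.

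\begin{lem}\label{lem-cont}
Up to orientation preserving isometry, the image depends continuously on
$(P,\la)$.
\end{lem}
\begin{proof}
For bounded $P$, comparison with a multiple of the Poincar\'e metric of a disc
bounds $w$ from above on compact sets. We also have $w\ge\frac12\log|P|$ and
$0\le w_{z\bar z}\le e^{2w}$. Harnack's inequality, interior estimates and
uniqueness now show that $w$ depends continuously on $P$ in
$C^\infty_{\rm loc}$. So the normalized maps converge locally uniformly when
$(P,\la)$ converges. Any limit of their vertex sets has at most $N$ points, and
its convex hull contains the image of the limit map. It must therefore be the
vertex set of that image.
\end{proof}

\subsection{The vertices of a polynomial}
Let $V\in\cP$ and let $S$ be the space of solutions of $y''=Vy$. By Sibuya
\cite{Si}, there is a nonzero solution $y_j$, entire in $(x,V)$, which tends to
zero in $\Sigma_j$. It is unique up to a factor, and $y_j,y_{j+1}$ are
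independent. With a suitable normalization, as $x\to\infty$ in
$|\arg x|\le\pi/(2N)$,
\begin{equation}\label{eq-asym}
y_0\sim x^{-n/4}e^{-W},\quad y_0'\sim-x^{n/4}e^{-W},\quad
y_1\sim x^{-n/4}e^{W},\quad y_1'\sim x^{n/4}e^{W},
\end{equation}
locally uniformly in $V$. Here
$W=\frac2Nx^{N/2}+\sum_{2\le k<N/2}\beta_kx^{N/2-k}+\beta\log x$, and
$\beta_k,\beta$ are polynomials in the coefficients of $V$.

Let $f(x)\in\mathbb P(S)$ be the line of solutions vanishing at $x$. In an
affine coordinate on $\mathbb P(S)$, $f$ is a ratio of two independent
solutions. It is locally univalent, has Schwarzian derivative $-2V$, and tends
to $v_j=[y_j]$ in $\Sigma_j$. By Nevanlinna \cite{Nev}, the singularities of
$f^{-1}$ are $N$ logarithmic branch points. The $j$th lies over $v_j$ and is
reached through $\Sigma_j$. Conversely, a locally univalent meromorphic
function whose inverse has just $N$ singularities, all logarithmic, arises in
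this way after an affine change of variable.

We shall need the Taylor series of the vertices at $V=x^n$. Choose the
coordinate in which $f=x+O(x^3)$, and put $\sigma=y_0'/y_0$. Then
\begin{equation}\label{eq-vj}
v_0(V)=-1/\sigma(0),\qquad v_j(V)=\omega^jv_0(T_\omega^jV).
\end{equation}
Write $V=x^n+q$ and let $\sigma_d$ be the part of $\sigma$ of degree $d$ in
$q$. By \eqref{eq-asym} and Cauchy's estimate, $\sigma_d$ has polynomial growth
on $\R_+$. With $y_*=\sqrt x\,K_{1/N}(2x^{N/2}/N)$, the equation
$\sigma'+\sigma^2=V$ therefore gives
\begin{equation}\label{eq-ric}
\sigma_0=\frac{y_*'}{y_*},\qquad
\sigma_d(x)=-\frac1{y_*(x)^2}\int_x^\infty y_*^2
\Big(\delta_{d1}\,q-\sum_{0<l<d}\sigma_l\sigma_{d-l}\Big).
\end{equation}
For $d=1$, the classical Mellin transform of $K_{1/N}^2$ yields
\begin{equation}\label{eq-first}
\begin{split}
v_j&=\omega^jv_0(x^n)\Big(1-\sum_{k=2}^ng_k\omega^{-jk}a_k+O(|a|^2)\Big),\\
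g_k&=\frac{\sin(\pi/N)}{\pi N^{2k/N}}\,
\frac{\Gamma(1-\frac{k-1}N)\,\Gamma(1-\frac kN)^2\,\Gamma(1-\frac{k+1}N)}
{\Gamma(2-\frac{2k}N)}>0.
\end{split}
\end{equation}

\subsection{Polygonal polynomials}
By \eqref{eq-vj}, $x^n$ is polygonal and $\Pi(x^n)$ is regular. Let $\cL$ be
the connected component of the set of polygonal $V\in\cP$ which contains $x^n$.

\begin{lem}\label{lem-L}
The vertex map is locally biholomorphic near $\cL$, and it maps $\cL$
bijectively onto the space of labelled ideal $N$-gons. Thus $\cL$ is a totally
real, real analytic submanifold diffeomorphic to $\R^{n-1}$. It is the only
component invariant under $T_\omega$.
\end{lem}
\begin{proof}
We recall the classical argument that the vertex map is a holomorphic covering
over the moduli space of $N$ distinct points; compare \cite{Nev,Ba}. Over a
small open set of configurations $t$, choose diffeomorphisms $\psi_t$ of the
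sphere, holomorphic in $t$, which carry a fixed configuration to $t$ and are
translations near its points. Suppose that $f$ has the vertices $t_0$. Solving
a Beltrami equation, we find quasiconformal maps $\phi_t$ of $\C$ such that
\begin{equation}\label{eq-qc}
f_t=\psi_t\circ\psi_{t_0}^{-1}\circ f\circ\phi_t^{-1}
\end{equation}
is meromorphic and depends holomorphically on $t$. By Nevanlinna's theorem,
this is a holomorphic section of the vertex map through $f$, defined over the
whole open set. Both spaces have dimension $n-1$, so the covering property
follows.

The labelled ideal polygons form a totally real copy of $\R^{n-1}$. Hence every
component of the polygonal set is mapped bijectively onto it. If a component is
invariant under $T_\omega$, then its point over the regular polygon is fixed by
$T_\omega$. But $x^n$ is the only fixed point of $T_\omega$.
\end{proof}

For $V\in\cL$, let $D(V)\subset\mathbb P(S)$ be the open disc containing
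$\Pi(V)$.

\begin{lem}\label{lem-Omega}
There is a branch of $f^{-1}$ on $D(V)$, continuous in $V\in\cL$, which tends
to infinity exactly at the vertices. Its image $\Omega(V)$ satisfies
$\Omega(V)=\omega\,\Omega(T_\omega V)$. Moreover, there is a real analytic
function $\kappa$ on $\cL$ such that the following hold, uniformly on compact
subsets of $\cL$.
\begin{enumerate}
\item As $x\to\infty$ in $\Omega(V)$, we have $\arg x^N\to0$. If also
$x\in\Sigma_j$, then $f(x)\to v_j$.
\item $\Omega(V)$ contains all large $x$ with $|\arg x|\le\pi/(2N)$ and
$\im W(x)=\kappa(V)$.
\end{enumerate}
\end{lem}
\begin{proof}
The map $f$ is a covering away from the vertices. So each branch of $f^{-1}$ is
defined on all of $D(V)$ and extends across the rest of its boundary. For
$V=x^n$, take the branch with $f^{-1}(0)=0$. Since $f$ maps the ray
$\omega^j\R_+$ onto the radius ending at $v_j$, this branch runs into the $j$th
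logarithmic branch point at $v_j$. It is also invariant under the rotation. We
continue it over the simply connected manifold $\cL$. By \eqref{eq-qc}, where
$\psi_t$ may be taken to preserve the circle for polygonal $t$, it still runs
into all the branch points. The equivariance follows from the uniqueness of
continuation.

It remains to look near $v_0$. In the coordinate $f=y_1/y_0$ we have
$v_0=\infty$ and $v_1=0$, so $D(V)$ is a half plane
$|\arg f-2\kappa|<\pi/2$. By \eqref{eq-asym}, $\frac12\log f=W+o(1)$. This
function maps the far part of $|\arg x|\le\pi/(2N)$ univalently onto a region
containing the right end of every horizontal strip. Hence the part of
$\Omega(V)$ over a neighborhood of $v_0$ is given by
$|\im\frac12\log f-\kappa|<\pi/4$, for one continuous determination of
$\kappa$. This proves (1) and (2).
\end{proof}

\section{Sections and frames}\label{sec-frames}

We call a continuous map $Q:\overline\D\to\cP$ \emph{admissible} if it is
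holomorphic in $\D$ and $\la^{-1}Q_\la$ is polygonal for $|\la|=1$. In this
section we fix an admissible $Q$ and write $P=Q_0$.

For $\la=\mu^N$, the substitution $x=\mu\xi$ transforms
\begin{equation}\label{eq-ode}
y''=\la^{-1}Q_\la(x)\,y
\end{equation}
into the equation with potential $V_\mu=T_\mu Q_{\mu^N}\in\cP$. Since
$V_{\omega\mu}=T_\omega V_\mu$, Lemma~\ref{lem-L} shows that $V_\mu\in\cL$ for
$|\mu|=1$. By Schwarz reflection, $Q$ extends holomorphically across the unit
circle.

We write $S_\la$ and $f_\la$ for the solution space and the map $f$ of
\eqref{eq-ode}. For $|\la|=1$, the domain $\Omega_\la=\mu\,\Omega(V_\mu)$ does
not depend on the choice of $\mu$, and $f_\la$ maps it conformally onto the
disc $D_\la$ containing $\Pi_\la=\Pi(\la^{-1}Q_\la)$. A \emph{section through}
$z\in\C$ is a continuous function $x$ on $\overline\D$, holomorphic in $\D$,
with
$$
x(0)=z,\qquad x(\la)\in\Omega_\la\quad\text{for }|\la|=1.
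$$
The norms $\|\cdot\|_p$ are taken on the unit circle with measure
$d\theta/2\pi$.

\begin{lem}\label{lem-sec}\leavevmode
\begin{enumerate}
\item There is a section through every $z\in\C$.
\item Every section through $z$ satisfies $\|x\|_N\le C(1+|z|)$.
\item If $x_r$ is a section through $r\omega^j$, then
$x_r/r\to\omega^j(1+\la)^{2/N}$ in $L^N$ as $r\to+\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We first construct an $N$-valued section. For $|\mu|=1$, the curve of
Lemma~\ref{lem-Omega}(2) for $V_\mu$ is, far out, a graph
$\im\xi=h(\mu,\re\xi)$. The form of $W$ shows that $h$ and its first
derivatives tend to zero uniformly as $\re\xi\to+\infty$. For a real function
$\psi$ on the circle, let $\tilde\psi$ be its conjugate function with mean
zero. For large $L$, the map
$$
\psi\longmapsto h\big(\mu,\,L+2\re(z/\mu)-\tilde\psi\big)
$$
preserves the closed unit ball of $W^{1,2}(S^1)$. It also contracts the $L^2$
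distance, for which this ball is complete. Let $\psi$ be the fixed point. Then
$$
X(\mu)=z+L\mu+\bar z\mu^2+i\mu(\psi+i\tilde\psi)
$$
extends holomorphically to $\D$, with $X(0)=z$. For $|\mu|=1$, the point
$X(\mu)/\mu$ lies on the graph, so $X(\mu)\in\Omega_{\mu^N}$.

Let $K_\la\subset\Omega_\la$ correspond under $f_\la$ to the closed hyperbolic
disc of a fixed large radius about the barycenter of the vertices. The compact
set $K=\{(\la,x):|\la|=1,\ x\in K_\la\}$ then contains the boundary of the
analytic disc $\mu\mapsto(\mu^N,X(\mu))$. So $(0,z)$ lies in the polynomial
hull $\widehat K$. S\l odkowski \cite{Sl1} proved that, for a compact subset of
$S^1\times\C$ whose fibers are simply connected continua, the part of the hull
over $\D$ is a union of graphs of bounded holomorphic functions. Let $x$ be
such a function with $x(0)=z$. The part of $\widehat K$ over the circle is $K$
itself. By compactness, $x(r\la)$ is therefore a section for $r<1$ close to
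$1$.

(2) By Lemma~\ref{lem-Omega}(1), for each $\delta>0$ there is a $C_\delta$ such
that
\begin{equation}\label{eq-spike}
\big|\,x^N/\la-|x|^N\big|\le\delta|x|^N+C_\delta\qquad(x\in\Omega_\la).
\end{equation}
The mean of $x(\la)^N/\la$ on the circle is $Nz^{N-1}x'(0)$, and
$|x'(0)|\le\|x\|_N$. Taking $\delta=1/2$, we obtain
$\|x\|_N^N\le2N|z|^{N-1}\|x\|_N+C$, which gives (2).

(3) Let $\eta$ be a weak limit in $L^N$ of a subsequence of $\eta_r=x_r/r$. By
\eqref{eq-spike}, the Fourier coefficients of $|\eta_r|^N$ converge to the
Laurent coefficients of $\eta^N/\la$. These are therefore the coefficients of a
positive measure. Hence $\eta^N=1+b\la+\la^2$ with
$b=\lim\|\eta_r\|_N^N\ge2$. If $b>2$, this polynomial has a simple zero in
$\D$, which is impossible for an $N$th power. So $b=2$ and
$\eta=\omega^j(1+\la)^{2/N}$. Since $\|\eta\|_N^N=2$, the norms converge, and
the convergence is strong.
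\end{proof}

Let $s_x,c_x\in S_\la$ be the solutions with Cauchy data $(y,y')=(0,1)$ and
$(1,0)$ at $x$. The basis $\Phi_x=(s_x,\la c_x)$ satisfies
\begin{equation}\label{eq-Phi}
\partial_x\Phi_x=-\Phi_x\begin{pmatrix}0&Q_\la(x)\\ \la^{-1}&0\end{pmatrix}.
\end{equation}
Hence $\Phi_{z+\la t}=\Phi_zM(\la,t)$, where $M$ solves a linear equation in
$t$ which is regular at $\la=0$. Thus $M$ is holomorphic on
$\overline\D\times\C$, and
\begin{equation}\label{eq-M}
\det M=1,\qquad M(0,t)=\begin{pmatrix}1&0\\-t&1\end{pmatrix}.
\end{equation}
For $|\la|=1$, let $H_\la$ be the Hermitian form on $S_\la$ whose positive
lines are the points of $D_\la$ and whose determinant in the bases $\Phi_x$ is
$-1$. Let $J=\operatorname{diag}(1,-1)$, and let $\cO$ be the ring of functions
holomorphic near $\overline\D$. The next lemma is the global Iwasawa
factorization.

\begin{lem}\label{lem-frame}
For every $z\in\C$, there are a unique $w=w(z)\in\R$ and a unique
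$G\in SL_2(\cO)$ with
$$
G(0)=\begin{pmatrix}e^{w/2}&0\\ *&e^{-w/2}\end{pmatrix}
$$
such that $H_\la$ has matrix $J$ in the basis $E=(e_+,e_-)=\Phi_zG$ for all
$|\la|=1$. They depend smoothly on $z$. Moreover, there is a section
$\la\mapsto x_\la(z)$ through $z$, continuous in $z$, along which $e_+$
vanishes.
\end{lem}
\begin{proof}
We identify $\mathbb P(S_\la)$ with $\C\mathbb P^1$ by means of $\Phi_z$. Let
$F(\la,t)$ be the line spanned by the first column of $M$. Then
$F(\la,t)=f_\la(z+\la t)$ for $\la\ne0$, and $F(0,t)=[1:-t]$. For every $\la$,
$F$ is locally univalent in $t$.

Consider the space of continuous maps $\tau:\overline\D\to\C\mathbb P^1$,
holomorphic in $\D$, with $\tau(\la)\in D_\la$ for $|\la|=1$. A section
$x=z+\la t(\la)$ gives such a map $\tau=F(\la,t(\la))$. By
Lemma~\ref{lem-sec}(1), there is a path component $\cC$ containing a map of
this form.

We claim that every element of $\cC$ is of this form. Indeed, let $\tau_s$,
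$0\le s\le1$, be a path starting at such a map. We lift it through the local
homeomorphism $(\la,t)\mapsto(\la,F(\la,t))$. As long as the lift $t_s$ exists
on all of $\overline\D$, it is holomorphic in $\la$. Its boundary values are
given by $f_\la^{-1}:D_\la\to\Omega_\la$, so they are bounded independently of
$s$. By the maximum principle, the lift stays in a compact set. It therefore
continues up to $s=1$, which proves the claim. In particular,
$\tau(0)=[1:-x'(0)]$ for some section $x$, and Lemma~\ref{lem-sec}(2) gives:
\begin{equation}\label{eq-omit}
\text{the values $\tau(0)$, $\tau\in\cC$, omit a neighborhood of $[0:1]$.}
\end{equation}

We now apply Birkhoff's factorization \cite[Chapter 8]{PS} to the matrix of
$H_\la$. After a change of basis in $GL_2(\cO)$, this matrix becomes
$H=U\operatorname{diag}(\la^k,\la^{-k})$. Here $k\ge0$, and $U$ is holomorphic
and invertible for $1\le|\la|\le\infty$.

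Suppose that $k>0$. Then $H_{22}$ is real on the circle and vanishes at
infinity, so $H_{22}=0$. It follows that $U_{12}$ has no zeros. Hence
$H_{21}=\overline{H_{12}}=\la^k\beta$ for a unit $\beta\in\cO$. In coordinates
$(p,q)$, the form is $H_{11}|p|^2+2\re(\la^k\beta p\bar q)$. It is preserved by
the connected group of transformations
$$
(p,q)\longmapsto\big(p,\ q+(b-\bar b\la^{2k})\beta p\big),\qquad b\in\C.
$$
This group acts on $\cC$, and at $\la=0$ it is transitive on the complement of
one point of $\C\mathbb P^1$. By composing with a M\"obius map near the
identity, we find a $\tau\in\cC$ for which $\tau(0)$ is not that point. This
contradicts \eqref{eq-omit}.

So $k=0$. Then $H$ extends holomorphically to both sides of the circle and is
constant. We may assume that $H=J$ in a basis $(e_+,e_-)$. Writing lines as
$[e_++\tau e_-]$, we see that the elements of $\cC$ are meromorphic functions
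with $|\tau|<1$ on the circle. If $\tau\in\cC$, then also
$b\,\tau\circ\varphi\in\cC$ for $0<|b|\le1$ and
$\varphi\in\operatorname{Aut}(\D)$. If $\tau$ had a pole, these maps would take
every nonzero value at $\la=0$, again contradicting \eqref{eq-omit}. Thus
$\tau$ is holomorphic, and $\cC$ contains all constants of modulus less than
$1$.

By \eqref{eq-omit}, the line $[0:1]$ at $\la=0$ then lies outside the closed
disc $|\tau|\le1$. After a constant change of basis in $U(1,1)$, it is spanned
by $e_-$, and $G(0)$ is lower triangular with positive diagonal. The unit
$\det G$ has modulus $1$ on the circle, so it equals $1$. Since
$[e_+]\in\cC$, it comes from a section $x_\la(z)$.

Two such bases differ by an element of $SL_2(\cO)$ which preserves $J$ on the
circle. It is constant by reflection, and being lower triangular with positive
diagonal, it is the identity. Finally, the linearization of the condition on
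$G$ is
\begin{equation}\label{eq-lin}
\Xi\longmapsto\Xi^*J+J\Xi,
\end{equation}
where $\Xi$ is holomorphic and $\Xi(0)$ is lower triangular with real diagonal.
This is an isomorphism onto the Hermitian loops, both in $L^2$ and in H\"older
norms. So $G$ is smooth in $z$ by the implicit function theorem. The boundary
values $x_\la(z)=f_\la^{-1}([e_+])$ are then continuous in $z$, and so are the
interior values.
\end{proof}

The usual computation of the loop group method \cite{DPW} now gives the
following.

\begin{cor}\label{cor-lax}
The frame $E$ satisfies $E_z=EA$ and $E_{\bar z}=EB$, where
\begin{equation}\label{eq-lax}
A=\begin{pmatrix}-w_z/2&-Pe^{-w}\\-\la^{-1}e^w&w_z/2\end{pmatrix},\qquad
B=\begin{pmatrix}w_{\bar z}/2&-\la e^w\\-\bar Pe^{-w}&-w_{\bar z}/2\end{pmatrix}.
\end{equation}
For $|\la|=1$, the map $u_\la(z)=[e_+]=f_\la(x_\la(z))$ into $D_\la$ is the
complete harmonic embedding with Hopf differential $4\la^{-1}P\,dz^2$.
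\end{cor}
\begin{proof}
The matrix $B=G^{-1}G_{\bar z}$ is holomorphic in $\la$, and $B(0)$ is lower
triangular with diagonal $\pm w_{\bar z}/2$. Since $H_\la$ does not depend on
$z$, we have $A=-JB^*J$ on the circle. So $A$ contains no positive powers of
$\la$, and its constant term is upper triangular with diagonal $\mp w_z/2$. On
the other hand, \eqref{eq-Phi} gives
$$
A=G^{-1}G_z-G^{-1}\begin{pmatrix}0&Q_\la\\ \la^{-1}&0\end{pmatrix}G.
$$
From this we read off the polar part of $A$, and that its upper right entry is
$-Pe^{-w}+O(\la)$. This proves \eqref{eq-lax}.

The diagonal part of the compatibility condition $B_z-A_{\bar z}+[A,B]=0$ is
the first equation in \eqref{eq-vortex}. The lower left entries of $A$ and $B$
give $du_\la$. They show that $u_\la$ is harmonic and induces the metric in
\eqref{eq-vortex}. By Li's uniqueness theorem, $u_\la$ differs from the
complete embedding by an isometry.
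\end{proof}

\section{Image of harmonic maps}\label{sec-image}

In this section we prove Theorem~\ref{A}. We first identify the image and prove
uniqueness. Existence will then follow by the method of continuity.

\begin{lem}\label{lem-image}
If $Q$ is admissible and $|\la|=1$, then $u_\la(\C)$ is the interior of
$\Pi_\la$. For almost every $\la$, the two labellings of the vertices agree. An
admissible $Q$ is determined by $Q_0$.
\end{lem}
\begin{proof}
Let $\la=e^{i\theta}$ and $\mu=e^{i\theta/N}$ with $|\theta|<\pi$. Then
$(1+\la)^{2/N}$ is a positive multiple of $\mu$. By Lemmas~\ref{lem-sec}(3)
and~\ref{lem-Omega}(1), every sequence $r\to\infty$ has a subsequence along
which
\begin{equation}\label{eq-limit}
u_\la(r\omega^j)\to v_j(V_\mu)\quad\text{for all $j$ and almost all $\la$.}
\end{equation}
For these $\la$, the ideal $N$-gon $u_\la(\C)$ has all the $v_j$ in its
closure, so it is the interior of $\Pi_\la$. The labellings agree because
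$\omega^j\in\mu\Sigma_j$. By continuity, $u_\la(\C)$ lies in the closed polygon
$\Pi_\la$ for every $\la$. An ideal $N$-gon contained in another one is equal
to it.

If two admissible maps have the same value at $0$, their harmonic maps differ
by isometries. We apply \eqref{eq-limit} along a common subsequence. It shows
that the two polynomials $V_\mu\in\cL$ have the same labelled vertices for
almost all $\la$. They are then equal by Lemma~\ref{lem-L}.
\end{proof}

We also need the infinitesimal form of this uniqueness. For $\la=\mu^N$ on the
circle, put $\cL_\la=T_\mu^{-1}\cL$. The boundary condition for admissible maps
reads $Q_\la\in\cL_\la$.

\begin{lem}\label{lem-jacobi}
Let $Q$ be admissible. Let $\dot Q_\la$ be a polynomial of degree at most
$n-2$, continuous in $\la\in\overline\D$ and holomorphic in $\D$, which is
tangent to $\cL_\la$ at $Q_\la$ for $|\la|=1$. If $\dot Q_0=0$, then
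$\dot Q=0$.
\end{lem}
\begin{proof}
By reflection, $\dot Q$ extends across the circle. Put $Q^\ep=Q+\ep\dot Q$; a
dot will denote the derivative at $\ep=0$. For real $\ep$ and $|\la|=1$, the
vertices lie on a circle up to $O(\ep^2)$. So there is a smooth family of
Hermitian forms $H^\ep_\la$ of determinant $-1$, extending $H_\la$, with
$H^\ep_\la(y_j^\ep,y_j^\ep)=O(\ep^2)$ for all $j$. By \eqref{eq-lin}, the frame
$E^\ep$ exists for bounded $z$ and small $\ep$. The computation in
Corollary~\ref{cor-lax} applies to it with the same $P$. Hence
\begin{equation}\label{eq-wdot}
\dot w_{z\bar z}=2\big(e^{2w}+|P|^2e^{-2w}\big)\dot w\quad\text{on }\C.
\end{equation}

For $x\in\Omega_\la$, identify $S^\ep_\la$ with $S_\la$ through the Cauchy data
at $x$. Let $\dot H_x$ be the resulting matrix of $\dot H_\la$ in an
$H_\la$-orthonormal basis whose first vector vanishes at $x$. We claim that
\begin{equation}\label{eq-Hdot}
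H_\la(s_x,s_x)\le C,\qquad|\dot H_x|\le C(1+|x|)^{N/2}
\qquad\text{if }f_\la(x)\in\Pi_\la.
\end{equation}
By compactness, it suffices to prove this near a vertex. We pass to the
equation with potential $V_\mu$, choosing $\mu$ so that this vertex is $v_0$,
and we still call the variable $x$. Represent solutions by their weighted data
$(x^{n/4}y(x),x^{-n/4}y'(x))$. Consider the basis
$(e^{W(x)}y^\ep_0,\,e^{-W(x)}y^\ep_1)$. For complex $|\ep|\le|x|^{-N/2}$ we have
$W^\ep(x)-W(x)=O(1)$. So, by \eqref{eq-asym}, the weighted data of this basis
form a bounded matrix of determinant $2$. By Cauchy's estimate, its derivative
in $\ep$ is $O(|x|^{N/2})$. In this basis, $H^\ep_\la$ is off-diagonal to first
order in $\ep$, and its entries and their first derivatives are bounded. Thus,
in terms of weighted data, $H_\la$ is bounded and $\dot H_\la$ is
$O(|x|^{N/2})$.

It remains to see that the orthonormal basis has bounded weighted data. The
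vector with data $(0,1)$ has coefficients tending to $\mp\frac12$ in the above
basis. So the value of $H_\la$ on it is comparable to $\cos\vartheta$, where
$\vartheta$ is the angle between $y_1(x)/y_0(x)$ and the inner normal of the
half plane $D_\la$. Near $v_0=\infty$, the polygon is a half strip parallel to
this normal. Hence $\vartheta\to0$, the value is bounded below, and
\eqref{eq-Hdot} follows.

Now take $x=x_\la(z)$, which is allowed by Lemma~\ref{lem-image}. Under the
above identification, write $\dot E=E\,\Xi$. By \eqref{eq-M}, $\Xi$ is
holomorphic in $\la$, and $\Xi(0)$ is lower triangular with diagonal
$\pm\dot w/2$. Moreover, $\Xi^*J+J\Xi=-\dot H_x$. From \eqref{eq-Hdot} and
Lemma~\ref{lem-sec}(2), we obtain
\begin{equation}\label{eq-Xi}
\|\Xi\|_2\le C(1+|z|)^{N/2}.
\end{equation}
In particular, $\dot w$ has polynomial growth. The coefficient in
\eqref{eq-wdot} is bounded below by a positive constant. Comparison with small
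multiples of $\cosh(b\re z)+\cosh(b\im z)$, for a small $b>0$, then shows that
$\dot w=0$.

Therefore $E^\ep$ and $E$ satisfy the same system \eqref{eq-lax} to first
order. For $0<|\la|<1$, the isomorphism $E^\ep E^{-1}:S_\la\to S_\la^\ep$ is
thus independent of $z$ to first order. We now use this isomorphism to identify
the two spaces. Let $\dot x$ be the variation of the zero $x=x_\la(z)$ of
$e_+$. Then $\dot x=\chi(x)$, where $\chi=-\dot f_\la/f_\la'$ is an entire
function independent of $z$. On the other hand, the Wronskian $e_+'e_--e_+e_-'$
is $\la$, so
$$
\dot x=-\Xi_{21}\,e_-(x)/e_+'(x)=-\la\,\Xi_{21}/e_+'(x)^2 .
$$
The function $e_+'(x_\la(z))$ is a diagonal entry of the triangular matrix
$M^{-1}G$, so it is holomorphic and without zeros in $\D$. On the circle,
$|e_+'(x)|^{-2}=H_\la(s_x,s_x)\le C$. Hence \eqref{eq-Xi} gives
$|\chi(x_\la(z))|\le C(1+|z|)^{N/2}$ for $0<|\la|\le\frac12$.

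By Lemma~\ref{lem-sec}(2), $|x_\la(z)-z|\le\frac12(1+|z|)$ for all $z$ when
$\la$ is small. The continuous map $z\mapsto x_\la(z)$ is then proper of degree
one, hence onto, and $|z|\le2|x_\la(z)|+1$. So $\chi$ is a polynomial. Varying
the Schwarzian derivative, with $V=\la^{-1}Q_\la$, we find
$$
\la^{-1}\dot Q_\la=\tfrac12\chi'''-2V\chi'-V'\chi .
$$
If $\chi\ne0$, the right side has degree at least $n-1$. Hence $\dot Q_\la=0$
for all small $\la$, and so for all $\la$.
\end{proof}

\begin{thm}\label{thm-main}
For every $P\in\cP$, there is exactly one admissible $Q$ with $Q_0=P$, and it
depends real analytically on $P$. For $|\la|=1$, the image of the complete
harmonic embedding with Hopf differential $4\la^{-1}P\,dz^2$ is, up to
isometry, the interior of $\Pi(\la^{-1}Q_\la)$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem-image}, only existence and analyticity remain. The set of $P$
for which $Q$ exists contains $z^n$, with $Q_\la\equiv x^n$. We show that this
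set is open and closed.

The condition $Q_\la\in\cL_\la$ is a real analytic, totally real boundary
condition, which we consider in a H\"older class; see \cite{Gl}. Its
linearization, restricted to $\dot Q_0=0$, is a Fredholm operator. The index
depends only on the homotopy class of the loop of tangent spaces
$T_{Q_\la}\cL_\la$. Since the $\cL_\la$ are contractible, it equals the index
at $Q\equiv x^n$.

By \eqref{eq-first}, a vector $(b_k)$ is tangent to $\cL$ at $x^n$ if and only
if $\re\sum g_k\omega^{-jk}b_k=0$ for all $j$. Indeed, infinitesimal M\"obius
maps only contribute the frequencies $0,\pm1$ in $j$. So the operator at
$Q\equiv x^n$ is
$$
(\dot a_2,\dots,\dot a_n)\longmapsto\re\sum_{k=2}^ng_k\,\mu^{-k}\dot a_k(\mu^N).
$$
Its target consists of the real functions of $\mu$ with no frequencies
congruent to $0,\pm1$ modulo $N$. The numbers $jN-k$, with $j\ge1$ and
$2\le k\le n$, run exactly once through the remaining positive frequencies.
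Hence this operator is invertible, and the index is zero. By
Lemma~\ref{lem-jacobi}, the linearization is then invertible at every
admissible $Q$. The implicit function theorem gives openness and real
analyticity.

Now let $Q^{(l)}$ be admissible with $Q^{(l)}_0\to P$. By
Lemmas~\ref{lem-cont}, \ref{lem-L} and~\ref{lem-image}, the loops
$\mu\mapsto V^{(l)}_\mu$ converge uniformly in the quotient of $\cL$ by the
finite group generated by $T_\omega$. Being continuous lifts, they are
equicontinuous and stay in a compact subset of $\cL$. So a subsequence
converges uniformly in $\cL$. By the maximum principle, the corresponding
$Q^{(l)}$ converge uniformly on $\overline\D$. The limit is admissible and
equals $P$ at $0$.
\end{proof}

We next solve the boundary condition explicitly. Let
$$
\Theta(V)=\log\frac{(v_1-v_{-1})(v_2-v_0)}{(v_0-v_{-1})(v_2-v_1)},
$$
which is real on $\cL$. Its Taylor series at $x^n$ is given by \eqref{eq-vj}
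and \eqref{eq-ric}. We write it as
$\Theta=\log(4\cos^2\frac\pi N)+\sum_k\theta_ka_k+R(a)$, where $R=O(|a|^2)$. By
\eqref{eq-first},
$$
\theta_k=\frac{4g_k\,e^{-\pi ik/N}}{\sin(2\pi/N)}\,
\sin\frac{(k-1)\pi}N\,\sin\frac{k\pi}N\,\sin\frac{(k+1)\pi}N\ne0 .
$$
Put $b_k(\mu)=a_k\mu^{-k}+\sum_{j\ge1}a_{k,j}\,\mu^{jN-k}$, and let $[\mu^l]$
denote the coefficient of $\mu^l$. Consider the equations
\begin{equation}\label{eq-rec}
\theta_k\,a_{k,j}=\delta_{j1}\,\overline{\theta_{N-k}\,a_{N-k}}
+\overline{[\mu^{k-jN}]R(b)}-[\mu^{jN-k}]R(b).
\end{equation}
Since $R$ has no terms of degree less than $2$, they determine the $a_{k,j}$,
degree by degree, as formal power series in $(a,\bar a)$ without constant term.
Only finitely many $j$ occur in each degree. Let $\Theta_d(a,\bar a)$ be the
part of degree $d$ of $\Theta(b(1))$. For instance,
$\Theta_1=2\re\sum\theta_ka_k$.

\begin{thm}\label{thm-series}
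For every $P\in\cP$, we have
$$
\Theta(Q_1)=\lim_{\delta\to0^+}\sum_{d=0}^\infty
\frac{\Theta_d(a,\bar a)}{\Gamma(1+\delta d)}.
$$
For small $a$, the series $\sum\Theta_d$ itself converges to $\Theta(Q_1)$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm-main}, the coefficients $b_k(\mu)$ of $V_\mu$ have the
stated form, and they are convergent power series in $(a,\bar a)$ near $0$. The
function $\Theta(b(\mu))$ is real for $|\mu|=1$. Comparing its coefficients of
$\mu^{jN-k}$ and $\mu^{k-jN}$, we obtain \eqref{eq-rec}. This proves the second
assertion.

For arbitrary $a$, replace $a$ by $ta$. Then $\Theta(Q_1)$ is real analytic in
$t\in\R$, with Taylor series $\sum\Theta_dt^d$. So $t=1$ lies in the star of
holomorphy of this series. There it is summed to the function by
Mittag-Leffler's method \cite[Theorem 32]{Ha}.
\end{proof}

This completes the proof of Theorem~\ref{A}. As a check, we recover the theorem
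of \cite{AW}.

\begin{cor}[Au--Wan]\label{cor-AW}
Let $N=2m+2$ and $\nu=\pi\im c/N$. The image for $(z^{2m}-cz^{m-1})dz^2$ has
the vertices $\omega^{2j}$ and $\omega^{2j}e^{i\alpha}$, where
$$
\tan\frac\alpha2=\frac{\sin(\pi/(m+1))}{\cos(\pi/(m+1))+e^{2\nu}}.
$$
\end{cor}
\begin{proof}
The differential is equivalent to $4P\,dz^2$ with $P=z^{2m}-\frac c2z^{m-1}$.
For $V=x^{2m}+bx^{m-1}$, we have
$y_0=e^{-t/2}U(\frac12+\frac{b-1}N,1-\frac2N,t)$ up to a factor, where
$t=4x^{m+1}/N$ and $U$ is Tricomi's function. So $v_0$ is a constant multiple
of $\Gamma(\frac12+\frac{b-1}N)/\Gamma(\frac12+\frac{b+1}N)$. By \eqref{eq-vj},
$v_{j+2}=\omega^2v_j$ and
$$
\frac{v_1}{v_0}=\omega\,\frac{\cos(\pi(b-1)/N)}{\cos(\pi(b+1)/N)}
=\frac{e^{2\pi ib/N}+\omega}{e^{2\pi ib/N}+\bar\omega}.
$$
Thus $V$ is polygonal for imaginary $b$. It follows that
$Q_\la=x^{2m}-\frac12(c-\la\bar c)x^{m-1}$ is admissible. At $\la=1$ we have
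$b=-i\im c$, and so $\alpha=2\arg(e^{2\nu}+\omega)$.
\end{proof}

\section{The integral equation}\label{sec-GMN}

Whatever the functions under the integral sign, the right side of
\eqref{eq-GMN} is holomorphic and has no zeros in each sector. By
Theorem~\ref{thm-main}, the analytic continuations of the true cross-ratios are
the cross-ratios of $V_\mu$. We shall show that one of these can have a zero or
a pole. For this, we make the two vertices at the ends of a horizontal
trajectory coincide.

\begin{lem}\label{lem-eigen}
For every large odd $n$, there are $V\in\cP$ and $i\ne j$ such that $v_i=v_j$
and $V\,dx^2$ has a regular horizontal trajectory running from infinity in
$\Sigma_i$ to infinity in $\Sigma_j$.
\end{lem}
\begin{proof}
Choose an odd real polynomial $X$ with $0<X<1$ on $(0,1)$, $X(1)=1$, $X'(0)>0$
and $X'(1)>0$, such that $X(s_0)=\frac12$ and $X'(s_0)<0$ for some
$s_0\in(0,1)$. For small $\ep>0$,
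$$
\gamma(s)=X(s)+i\ep(s^2-1),\qquad-1\le s\le1,
$$
is a simple analytic arc from $-1$ to $1$ through $\D$. It is symmetric under
$x\mapsto-\bar x$, and it runs backwards at $s_0$. Let $\rho$ be an even real
polynomial, positive on $[-1,1]$, and define $U$ near the arc by
$U\,dx^2=\rho\,ds^2$. The arc is a horizontal trajectory of $U$. Along it, the
equation $y''=tUy$ reads
$$
dy/ds=\gamma'\,y',\qquad dy'/ds=t\rho\,y/\gamma' .
$$
Take the solution with $y=0$ and $y'=-1$ at $x=1$. Let $\rho\,ds$ approach two
point masses of size $|X'(s_0)|$ at $\pm s_0$. In the limit, $y$ is linear in
$x$ on each side of $s_0$, and $y'$ increases by $t/2+O(\ep)$ as $s$ decreases
through $s_0$. At $x_0=\gamma(0)$ we thus get $y'=t/2-1+O(\ep)$ and
$y=1-t/4+O(\ep)$. So we can fix a small $\ep$, and then $\rho$, such that
\begin{equation}\label{eq-sign}
\re(y'\bar y)(x_0)\ \text{ is negative for $t=1$ and positive for $t=3$.}
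\end{equation}
By Runge's theorem, we may replace $U$ by a nearby polynomial with
$U(-\bar x)=\overline{U(x)}$. Then \eqref{eq-sign} still holds and
$|\arg U(1)|<1/100$. Moreover, the trajectory of $U$ issuing from $1$ stays in
$\D$ until it crosses the imaginary axis transversally.

For large odd $n$, put $V=U-i|U(1)|x^n$. It has the same symmetry. In the
variable $\xi=e^{-\pi i/(2N)}x$,
$$
V\,dx^2=|U(1)|\,\big(q(\xi)+\xi^n\big)\,d\xi^2 .
$$
Here $q$ has fixed degree and bounded coefficients, and $|q-1|<1/50$ on a fixed
small disc about $1$. Hence $|q-1|\le|1+\xi^n|/50$ on the wedge
$|\xi|^n\ge\frac12$, $|\arg\xi|\le\pi/(3n)$. On this wedge, the horizontal
direction $(q+\xi^n)^{-1/2}$ increases $|\xi|$, and it points inwards along the
two straight edges. So the trajectory through $\xi=2^{-1/n}$ tends to infinity
in the sector around the positive $\xi$-axis.

In the opposite direction, $|\xi|$ decreases. As long as the trajectory stays
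in the small disc, its direction is within $\pi/6$ of $-1$. So, for small
$\delta$ and large $n$, it reaches $|x|=1-\delta$ at a distance $O(\delta)$
from $1$. Since $V\to U$ locally uniformly in $\D$, it then follows the
trajectory of $U$ and crosses the imaginary axis. By symmetry, it continues to
infinity in the mirror image of the first sector.

Let $y$ be the solution of $y''=tVy$ which decays in the first sector, where
$1\le t\le3$. In the variable $\xi$,
$$
-\re(y'\bar y)(1)=\int_1^\infty
\Big(|y'|^2+t\,|U(1)|\re(q+\xi^n)\,|y|^2\Big)d\xi,
$$
and $\re(q+\xi^n)\ge\xi^n/2$. For every $\delta>0$, we also have
$|y(1)|^2\le4\delta\int_1^\infty|y'|^2+\frac2\delta\int_{1+\delta}^{1+2\delta}|y|^2$.
It follows that $y(1)/y'(1)\to0$ as $n\to\infty$. Since $V$ is bounded on
$\overline\D$, a multiple of $y$ converges in $\D$ to the solution in
\eqref{eq-sign}. So, for large $n$, $\re(y'\bar y)(x_0)$ vanishes for some
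$t\in(1,3)$.

Now $\overline{y(-\bar x)}$ is the solution decaying in the mirror sector, and
its Wronskian with $y$ is $2\re(y'\bar y)(x_0)$. Hence the two corresponding
vertices of $tV$ coincide. An affine change of variable puts $tV\,dx^2$ in the
required form.
\end{proof}

\begin{lem}\label{lem-generic}
In Lemma~\ref{lem-eigen}, $V$ can be chosen with simple zeros and without
horizontal saddle connections.
\end{lem}
\begin{proof}
The existence of the trajectory is an open condition on $V$, by the structure
of trajectories near a pole of high order \cite{St}. Let $\Delta(V)$ be the
Wronskian of $y_i$ and $y_j$. It is entire, and $\Delta(x^n)\ne0$. So the zeros
of $\mu\mapsto\Delta(T_\mu V)$ are isolated. By Hurwitz's theorem, we may move
$V$ slightly within the hypersurface $\Delta=0$ so that it has simple zeros. We
may also take it to be a smooth point of this hypersurface.

Suppose that all nearby points of the hypersurface have a horizontal saddle
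connection. Then one of the countably many periods $Z$ is real and nonzero on a
subset of positive measure. So $Z$ equals a real constant $c\ne0$ on this piece
of the hypersurface. By homogeneity, $dZ\ne0$ wherever $Z\ne0$. Hence $\Delta$
vanishes on the smooth hypersurface $Z=c$ near $V$.

We now stretch the flat structure of $V\,dx^2$ vertically by a factor $r\ge1$.
This gives a continuous path $V^r\in\cP$ of polynomials with simple zeros. It
preserves the horizontal trajectories and all real periods. So the path lies in
$Z=c$, and analytic continuation along it gives $\Delta(V^r)=0$ for all $r$.

For large $r$, some trajectory from $\Sigma_i$ to $\Sigma_j$ is the middle line
of a horizontal strip of width $8$. On this strip, $x$ is a univalent function
of the natural parameter $s$. By Koebe's estimate, $\beta=x_{ss}/x_s$ satisfies
$|\beta|\le1$ on the middle line. The differential equation becomes
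$y_{ss}=y+\beta y_s$, and so
$$
\frac d{ds}\re(y_s\bar y)=|y_s|^2+|y|^2+\re(\beta y_s\bar y)>0 .
$$
Thus no nonzero solution decays at both ends. This contradicts
$\Delta(V^r)=0$.
\end{proof}

The following statement contains Theorem~\ref{B}.

\begin{thm}\label{thm-counter}
Let $V$ be as in Lemma~\ref{lem-generic}, and let $P=T_{1/\tau}V$ with $\tau>0$
small. Then the cross-ratios of the images for $4\zeta^{-2}P\,dz^2$,
$|\zeta|=1$, do not all extend to holomorphic functions without zeros on the
sector containing $\zeta=1$.
\end{thm}
\begin{proof}
The differential $P\,dz^2$ is equivalent to $\tau^NV\,dx^2$. So the sector and
its triangulation do not depend on $\tau$, and $ij$ is an edge of the
triangulation. Let $a_k$ be the coefficients of $V$. By
Theorem~\ref{thm-main} and the Schwarz lemma, $Q_\la=P+O(|\la|)$ uniformly for
$\tau\le1$. At $\mu=\tau\eta$, the coefficients of $V_\mu$ are therefore
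$\eta^{-k}a_k+O(\tau^{N-k})$. So $V_{\tau\eta}\to T_\eta V$ locally uniformly
as $\tau\to0$. By Hurwitz's theorem, $\Delta(V_\mu)$ has a zero
$\mu_0=\tau(1+o(1))$. The corresponding $\zeta=\mu_0^{N/2}$ lies in the sector.

The cross-ratios of $V_\mu$ are meromorphic for $0<|\mu|\le1$. By
Lemma~\ref{lem-image}, they agree with those of the images almost everywhere on
the circle. If the theorem were false, they would thus all be finite and
nonzero at $\mu_0$. We could then rebuild the vertices from them, one triangle
at a time. So there would be M\"obius maps $\varphi_\mu$ such that
$\varphi_\mu(v_l(V_\mu))\to v_l^*$ as $\mu\to\mu_0$, where the $v_l^*$ at the
two ends of each edge are distinct.

Since $v_i=v_j$ at $\mu_0$, the maps $\varphi_\mu$ diverge. Along a
subsequence, they converge to a constant $p^*$, locally uniformly away from one
point $p$. Hence, for each $l$, either $v_l(V_{\mu_0})=p$ or $v_l^*=p^*$.
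Neither alternative can hold for two consecutive indices. This is impossible,
because $N$ is odd.
\end{proof}

\begin{rem}
The same argument applies to the family $T_\eta V$ itself, which is the
equation $\hbar^2y''=Vy$ with $\hbar^2=\eta^N$. Its cross-ratios are the Borel
sums of the Voros symbols, and they are finite and nonzero for small $\hbar$ in
the sector \cite{Al}. We have shown that one of them has a zero or a pole at
$\hbar=1$. So the integral equation of \cite{Ga} cannot hold on the whole
sector.
\end{rem}

\section{Closed surfaces}\label{sec-closed}

We finish with the analogue of Theorem~\ref{thm-main} for a closed Riemann
surface $X=\D/\Gamma$. Following Bers, we represent each point $Y$ of its
Teichm\"uller space as a quotient of $\phi_Y(\D)$. Here $\phi_Y$ is a
quasiconformal map of $\C$, conformal outside $\D$, with
$\phi_Y(\zeta)=\zeta+O(1/\zeta)$. For $|\zeta|\ge1$, the value $\phi_Y(\zeta)$
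is a holomorphic function of $Y$. We call a holomorphic quadratic differential
$V\,dx^2$ on $Y$ \emph{Fuchsian} if a ratio of solutions of $y''=Vy$ maps
$\phi_Y(\D)$ conformally onto a round disc.

\begin{thm}
Let $P\,dz^2$ be a holomorphic quadratic differential on $X$. There is exactly
one map $\la\mapsto(X_\la,Q_\la)$ into the bundle of quadratic differentials
over Teichm\"uller space, holomorphic near $\overline\D$, such that
$(X_0,Q_0)=(X,P)$ and $\la^{-1}Q_\la$ is Fuchsian for $|\la|=1$. For $|\la|=1$,
the harmonic diffeomorphism from $X$ onto the hyperbolic surface $X_\la$ has
Hopf differential $4\la^{-1}P\,dz^2$.
\end{thm}
\begin{proof}
The existence is essentially the complex landslide of \cite{BMS}. Let $w$ be
the solution of \eqref{eq-vortex} on $X$, for which $\sup|P|e^{-2w}<1$
\cite{Wo}, and integrate \eqref{eq-lax} on $\D$. The map $[e_+]$ is equivariant
and has Beltrami coefficient $\la\bar Pe^{-2w}$. This coefficient defines
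$X_\la$ and a coordinate $x=\phi_\la(z)$. The diagonal gauge transformation
with entries $(e^w/x_z)^{\mp1/2}$ turns the lower left entry of $E^{-1}dE$ into
$-dx/\la$. By flatness, the diagonal entries are then $\pm h\,dx$, with $h$
regular at $\la=0$. Replacing $e_-$ by $e_--\la he_+$ removes them. By flatness
again, we arrive at \eqref{eq-Phi} with $Q_\la$ holomorphic and $Q_0=P$. For
$|\la|=1$, the map $[e_+]$ is the lifted harmonic diffeomorphism, so
$\la^{-1}Q_\la$ is Fuchsian.

Conversely, let such a map be given. Put $\Omega_\la=\phi_{X_\la}(\D)$, and
require sections to satisfy $x(\la)\in\Omega_\la$ on all of $\overline\D$.
There is a section through each $z\in\D$, because the holomorphic motion
$\phi_{X_\la}$ of $|\zeta|\ge1$ extends to a holomorphic motion of $\C$
\cite{Sl2}. All sections are bounded by $2$, by Koebe's theorem. For
$|\zeta|\ge1$, the function $x(\la)-\phi_{X_\la}(\zeta)$ has no zeros. So the
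distance from $x(\la)$ to the complement of $\Omega_\la$ attains its minimum on
the circle. Hence the lifts in the proof of Lemma~\ref{lem-frame} stay in a
compact subset of the domain of $F$, and that proof applies. So does the
derivation of \eqref{eq-lax}.

A deck transformation $\gamma_\la$ depends holomorphically on $\la$. It acts on
solutions, regarded as differentials of order $-\frac12$, and it preserves
$H_\la$. By \eqref{eq-M}, it carries $\Phi_z$ to $\Phi_{\gamma_0(z)}$ times an
element of $SL_2(\cO)$ which is lower triangular at $0$. By the uniqueness of
the frame, $u_\la=[e_+]$ is equivariant. For $|\la|=1$, it therefore descends
to the harmonic map $X\to X_\la$ compatible with the markings, and its Hopf
differential is $4\la^{-1}P\,dz^2$. By \cite{Wo}, this determines $X_\la$. The
Fuchsian condition then determines $Q_\la$ on the circle, and the identity
theorem determines the map on the disc.
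\end{proof}

\end{document}
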